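\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\Hn}{{\mathcal H}^{n-1}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Yau's lower bound with singular potentials]{The lower bound in Yau's conjecture for Schr\"odinger operators with critically singular potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the lower bound in Yau's nodal set conjecture for $-\Delta_g+V$ on compact manifolds of dimension $n\ge3$, for every real potential $V\in L^{n/2}$. This extends Logunov's theorem to the scaling-critical class, in which eigenfunctions can be unbounded and Harnack's inequality fails. The constant in the bound does not depend on $V$. We also obtain the corresponding form of Nadirashvili's conjecture, with a lower bound for the nodal volume that is linear in the doubling index, as in the result of Wang for harmonic functions. In this local estimate the exponent $n/2$ and the linear dependence are both optimal.
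\end{abstract}

\maketitle

\section{Introduction and main results}

Our goal in this paper is to obtain sharp lower bounds for the size of the nodal sets of eigenfunctions of
\begin{equation}\label{1.1}
H_V=-\Delta_g+V(x)
\end{equation}
on a compact connected Riemannian manifold $(M,g)$ without boundary, of dimension $n\ge3$. The only conditions that we shall place on the potential are that it be real and that
\begin{equation}\label{1.2}
V\in L^{n/2}(M).
\end{equation}
The metric is allowed to be Lipschitz, although the results appear to be new even on the flat torus.

When $V\equiv0$ and $g$ is smooth, Yau \cite{Yau} conjectured that the zero set of a real eigenfunction with eigenvalue $\la^2$ has $(n-1)$-dimensional measure comparable to $\la$. The lower bound was proved for surfaces by Br\"uning \cite{Br} and Yau, and both bounds were proved for analytic metrics by Donnelly and Fefferman \cite{DF}. For smooth metrics, Colding and Minicozzi \cite{CM} and Sogge and Zelditch \cite{SZ} obtained the lower bound $c\la^{(3-n)/2}$, and Logunov \cite{Lo} obtained the conjectured one. Counterexamples to the upper bound for smooth metrics were recently announced in \cite{OA}.

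The class \eqref{1.2} scales like the Laplacian, and it is the borderline one for unique continuation \cite{JK}, \cite{KT}. The $L^q$ theory of the eigenfunctions of $H_V$ was developed by Blair, Sire and Sogge \cite{BSS} and by Blair, Huang, Sire and Sogge \cite{BHSS}. Concerning nodal sets, Xu, Yau and Zhang \cite{XYZ} proved a polynomial \emph{upper} bound when $V$ satisfies \eqref{1.2} and is also in the Kato class. As for lower bounds, if $V\in L^p$ with $p>n$, one can divide locally by a positive solution. This gives a divergence form equation with Lipschitz coefficients, and Logunov's theorem is stated for such equations in \cite{LM}. For $p\le n$ the resulting coefficients need not be Lipschitz, and for $p=n/2$ they need not be uniformly elliptic. We know of no lower bound in the literature for these classes of potentials.

By a solution we shall always mean a real weak solution in $H^1$. Under \eqref{1.2}, solutions need not be continuous. For instance, $\log(1/|x|)$ and its reciprocal both solve equations with $L^{n/2}$ potentials near the origin, which also shows that Harnack's inequality fails. We therefore define the nodal set to be the closed set where $u$ changes sign,
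\begin{equation}\label{1.3}
Z(u)=\bigl\{x:\ |\{u>0\}\cap U|>0 \text{ and } |\{u<0\}\cap U|>0\ \text{ for all open } U\ni x\bigr\}.
\end{equation}
If $u$ is continuous, then $Z(u)\subset\{u=0\}$, so our bounds apply to the usual zero set.

Our main result is the following.

\begin{theorem}\label{yau}
There are constants $c,C>0$, depending only on $(M,g)$, with the following property. If $V\in L^{n/2}(M)$ is real and $u\not\equiv0$ solves $H_Vu=\la^2u$, then
\begin{equation}\label{1.4}
\Hn(Z(u))\ge c\la,\quad\text{provided that }\ \la\ge C\bigl(1+\|V\|_{L^{n/2}(M)}^{1/2}\bigr).
\end{equation}
Also, there is a $\la_V<\infty$ such that if $\la\ge\la_V$, then for every geodesic ball $B$ of radius at least $C/\la$,
\begin{equation}\label{1.5}
\Hn(Z(u)\cap B)\ge c\la\,\mathrm{Vol}_g(B).
\end{equation}
\end{theorem}

Here $\Hn$ is Hausdorff measure. We shall write $B_g(x,r)$ for geodesic balls and $B(x,r)$ for Euclidean ones. The power of $\la$ in these bounds cannot be raised, as one sees on the torus. The restriction on $\la$ in \eqref{1.4} is also of the correct order, since $u\equiv1$ is an eigenfunction when $V\equiv\la^2$.

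We shall derive Theorem~\ref{yau} from a scale-invariant local estimate.

\begin{theorem}\label{local}
There are $r_0,\e_0,c>0$, depending only on $(M,g)$, with the following property. Let $B=B_g(x,r)$ with $r\le r_0$, and let $u$ solve $H_Vu=0$ in $B$, where $V$ is real and $\|V\|_{L^{n/2}(B)}\le\e_0$. If $Z(u)$ meets $B_g(x,r/2)$, then
\begin{equation}\label{1.6}
\Hn(Z(u)\cap B)\ge c\,r^{n-1}\Bigl(1+\log\frac{\|u\|_{L^2(B_g(x,r/2))}}{\|u\|_{L^2(B_g(x,r/4))}}\Bigr).
\end{equation}
\end{theorem}

The proofs show that in both theorems $Z(u)$ may be replaced by the measure-theoretic boundary of $\{u>0\}$, which is a subset of it.

For harmonic functions, the bound $cr^{n-1}$ in \eqref{1.6} is Nadirashvili's conjecture, which was proved in \cite{Lo}. If $N$ denotes the doubling index, i.e., the logarithm in \eqref{1.6}, then Logunov's argument gains a factor $\exp(c\log N/\log\log N)$. For harmonic functions in $\R^n$ this was improved to $N^{1-\e}$ by Logunov, Priya and Sartori \cite{LPS} and to $N$ by Wang \cite{W}. Wang's proof uses the holomorphic extension of $u$, which is not available to us.

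The functions $\mathrm{Re}\,(x_1+ix_2)^k$ show that the dependence on $N$ in \eqref{1.6} is optimal. To see that the hypothesis on $V$ is optimal too, let $u\in C^\infty(\R^n)$ equal $1-|x|^{2-n}$ for $|x|\ge1/2$ and be negative for $|x|\le 1/2$. Then $V=\Delta u/u\in C_0^\infty(\R^n)$. The nodal set of $u(x/\delta)$ is the sphere of radius $\delta$, while the corresponding potential has $L^p$ norm $\delta^{n/p-2}\|V\|_p$. Letting $\delta\to0$, we see that Theorem~\ref{local} is false if $n/2$ is replaced by any smaller exponent, or if $\e_0$ is large.

If the constant is permitted to depend on $V$, then no restriction on $\la$ is needed.

\begin{corr}\label{cor}
Let $V\in L^{n/2}(M)$ be real. Then $\Hn(Z(u))\ge c_V(1+\la)$ for every solution of $H_Vu=\la^2u$, $\la\ge0$, that changes sign.
\end{corr}

Indeed, by \eqref{1.4} we need only consider $\la$ in a bounded interval. For such $\la$ there is an $r_V>0$ so that $V-\la^2$ has $L^{n/2}$ norm at most $\e_0$ on every ball of radius $r_V$. We then apply \eqref{1.6} to such a ball centered on $Z(u)$.

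The argument will not rely on the lower bounds in \cite{Lo}, \cite{LPS} or \cite{W}, but it borrows several ideas from these papers. The passage to a ball of nearly minimal nodal density, and the use of parallel chains of small balls, come from \cite{Lo}. The notion of stable growth is from \cite{LPS}. Fractional moments, there of $\nabla\log|u|$, are used in \cite{W}. The main new step is a summation over all scales, Lemma~\ref{carleson}, which needs no pointwise information about $u$. Apart from textbook material, the only result that we shall quote is a Carleman estimate of Koch and Tataru \cite{KT}, in the form given by Malinnikova and Vessella \cite{MV}.

We do not know whether Yau's lower bound holds for all Kato potentials, or for nonnegative $V\in L^p$ with $p<n/2$.

\section{Nodal volume and growth: Abstract lower bounds}\label{abstractsec}

In this section we shall prove an abstract version of Theorem~\ref{local} in which no equation appears. We fix an open ball $B_0\subset\R^n$, a set $Z\subset B_0$, a Borel measure $\mu$ on $B_0$, and a function $u\in L^2(B_0)$ that does not vanish almost everywhere on any ball. Whenever the balls involved lie in $B_0$, we set
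\begin{gather*}
m(x,r)=\log\|u\|_{L^2(B(x,r))},\qquad N(x,r)=m(x,2r)-m(x,r),\\
N^*(x,r)=\sup\{N(y,t):\ B(y,2t)\subset B(x,r)\}.
\end{gather*}
Then $m$ and $N$ are continuous. The function $N^*$ is lower semicontinuous in $x$, and it is monotone with respect to inclusion of balls.

We shall make three assumptions. The first is a doubling inequality: for some $C_0\ge1$ and some power of two $a\ge4$,
\begin{equation}\label{H1}
N(x,r)\le C_0\bigl(1+m(x,aR)-m(x,R)\bigr),\quad\text{if } r\le R\text{ and }B(x,aR)\subset B_0.
\end{equation}
The second says that growth forces the presence of $Z$: for some $N_0\ge1$,
\begin{equation}\label{H2}
Z\cap B(x,4r)\ne\emptyset,\quad\text{if } B(x,4r)\subset B_0\text{ and }N(x,r)>N_0.
\end{equation}
The third is a lower bound for $\mu$ when the growth is bounded: for each $K$ there is a $c_0(K)>0$ so that
\begin{equation}\label{H3}
\mu(B(z,r))\ge c_0(K)\,r^{n-1},\quad\text{if } z\in Z,\ B(z,r)\subset B_0\text{ and }N^*(z,r)\le K.
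\end{equation}
These conditions are unaffected by translations, by dilations (with $\mu$ scaled like $\Hn$), and by multiplying $u$ by a nonzero constant. Unless indicated otherwise, the constants in this section depend only on $n$, $a$, $C_0$, $N_0$ and the function $c_0$.

\begin{theorem}\label{abs}
Assume \eqref{H1}, \eqref{H2} and \eqref{H3}. If $\overline{B(x,8r)}\subset B_0$ and $Z$ meets $B(x,4r)$, then
\begin{equation}\label{2.4}
\mu(B(x,8r))\ge c\,r^{n-1}\bigl(1+N(x,r)\bigr).
\end{equation}
\end{theorem}

Define the integer $W$ by $2^W=8a$, and let
$$\nu(x,r)=\max\{N(x,r)-N_0,\,0\}.$$
If $B(y,2t)\subset B(x,r)$, then $B(y,2r)\supset B(x,r)$ and $B(y,2ar)\subset B(x,4ar)$. So \eqref{H1} at $y$, with $R=2r$, yields
\begin{equation}\label{2.5}
N^*(x,r)\le C_0\Bigl(1+\sum_{j=0}^{W-2}N(x,2^jr)\Bigr),\quad\text{if }B(x,4ar)\subset B_0.
\end{equation}
We shall say that $u$ has \emph{$\Theta$-stable growth} on $B(x,r)$ if $B(x,4r)\subset B_0$ and
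$$m(x,4r)-m(x,r)\le\Theta N(x,r).$$
A dyadic number is one of the form $2^{-l}$, $l\in\mathbb N$.

The proof of Theorem~\ref{abs} requires three lemmas. The first produces a ball on which $u$ is large at a scale much finer than the radius of the ball.

\begin{lemma}\label{high}
Let $\Theta\ge1$. For each sufficiently small dyadic $s$ there is an $N_1=N_1(\Theta,s)$ with the following property. If $u$ has $\Theta$-stable growth on $B(0,1)$, $m(0,1)=0$ and $N=N(0,1)\ge N_1$, then there is an $x_0$ with $|x_0|\le5/2$ so that
\begin{equation}\label{2.6}
m(y,s^{n+1})\ge\tfrac34N,\quad y\in B(x_0,s).
\end{equation}
\end{lemma}

\begin{proof}
Let $x_0$ maximize
$$f(x)=m(x,s)-2\Theta N\max\{|x|-2,0\}$$
over $|x|\le3$. We can cover $B(0,2)$ by $O(s^{-n})$ balls $B(x,s)$ with $|x|\le2$, and $m(0,2)=N$. Thus, if $N_1$ is large,
$$m(x_0,s)\ge f(x_0)\ge N-C\log(1/s)\ge0.$$
Since $m(x_0,s)\le m(0,4)\le\Theta N$, this forces $|x_0|\le5/2$. By maximality,
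$$m(x,s)\le m(x_0,s)+2\Theta N|x-x_0|,\quad\text{if }|x-x_0|\le1/2.$$

Assume that $(2a+1)s\le1/2$, and let $y\in B(x_0,s)$. Then $B(y,2as)$ is covered by $O(1)$ balls $B(x,s)$ with $|x-x_0|\le(2a+1)s$, while $B(y,2s)\supset B(x_0,s)$. Consequently,
$$m(y,2as)\le m(x_0,s)+C(1+\Theta sN),\qquad m(y,2s)\ge m(x_0,s).$$
By \eqref{H1}, $N(y,r)\le C(1+\Theta sN)$ for all $r\le 2s$. Summing over dyadic $r\in[s^{n+1},s]$ gives
$$m(y,s^{n+1})\ge N-C\log(1/s)\,(1+\Theta sN).$$
This implies \eqref{2.6} if $C\Theta s\log(1/s)\le1/8$ and $N_1\ge 8C\log(1/s)$.
\end{proof}

The next lemma says that large stable growth has to be shared among many small balls. What matters is that $\eta$ can be taken arbitrarily small.

\begin{lemma}\label{spread}
Given $\Theta\ge1$ and $\eta>0$, there are $L\in\mathbb N$, $N_2\ge1$ and $\gamma_2,\dots,\gamma_L\ge0$ with $\sum\gamma_l\le\eta$ for which the following holds. If $u$ has $\Theta$-stable growth on $B(x,R)$ and $N(x,R)\ge N_2$, then
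\begin{equation}\label{2.7}
N(x,R)^{1/2}\le\sum_{l=2}^L\gamma_l\,2^lR^{-n}\int_{B(x,3R)}\nu(y,2^{-l}R)^{1/2}\,dy.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $x=0$, $R=1$ and $m(0,1)=0$. Write $N=N(0,1)$. Let $s$ and $x_0$ be as in Lemma~\ref{high}, with $s^{n+1}=2^{-l_0}$. Let $\delta=2^{-L}$, where $L>l_0$ is large, and let $J=3\cdot2^L$. Let $k\ge1$ be the largest integer with $2\delta a^k\le1$. We shall fix $s$ and $L$ at the end, and we take
$$N_2=\max\{N_1,\ k,\ 4(L+J)N_0\}.$$

We first note that
\begin{equation}\label{2.8}
N(z,\delta)\le\e N,\quad \e=2C_0\Theta/k,\quad\text{if }|z|\le3\text{ and }m(z,2\delta)\ge0.
\end{equation}
Indeed, adding the inequalities \eqref{H1} with $R=2\delta a^i$, $0\le i<k$, gives
$$kN(z,\delta)\le C_0\bigl(k+m(z,1)-m(z,2\delta)\bigr)\le C_0(k+\Theta N).$$

For $y\in B(x_0,s)$ set $y_j=y-(1-j/J)x_0$, $0\le j\le J$. These points lie in $B(0,3)$, and $|y_{j+1}-y_j|\le\delta$. We claim that
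\begin{equation}\label{2.9}
N^{1/2}\le2\sum_{l=l_0+1}^L\nu(y,2^{-l})^{1/2}+4\e^{1/2}\sum_{j=0}^{J-1}\nu(y_j,\delta)^{1/2}.
\end{equation}
This is clear if $\sum_{l_0<l\le L}\nu(y,2^{-l})\ge N/4$. If not, then by \eqref{2.6}
$$m(y_J,\delta)=m(y,2^{-l_0})-\sum_{l=l_0+1}^LN(y,2^{-l})\ge\tfrac12N-LN_0\ge\tfrac14N+JN_0.$$
On the other hand, $m(y_0,\delta)\le0$, since $B(y_0,\delta)\subset B(0,1)$. Let $i<J$ be the last index with $m(y_i,\delta)\le0$. For $i\le j<J$ we have $m(y_j,2\delta)\ge m(y_{j+1},\delta)>0$, and so, by \eqref{2.8},
$$m(y_{j+1},\delta)-m(y_j,\delta)\le N(y_j,\delta)\le\e N.$$
Thus the numbers $\nu(y_j,\delta)$, $i\le j<J$, have sum at least $N/4$, and none of them exceeds $\e N$. The sum of their square roots is therefore at least $\frac14N(\e N)^{-1/2}$, which proves \eqref{2.9}.

We now average \eqref{2.9} over $y\in B(x_0,s)$. Each of the maps $y\to y_j$ is a translation, so we obtain \eqref{2.7} with
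$$\sum\gamma_l\le C_ns^{-n}\bigl(2^{-l_0}+\e^{1/2}\bigr)=C_n\bigl(s+s^{-n}\e^{1/2}\bigr).$$
This is at most $\eta$ if we first take $s$ small and then $L$ large.
\end{proof}

We can now sum over scales. Let $r_1=2^{-W}$. If $B(0,8)\subset B_0$ and $\Lambda\geq N_0$, we define
\begin{equation}\label{2.10}
\rho(z)=\sup\{r\in(0,r_1]:\ N^*(z,r)\le\Lambda\},\quad z\in B(0,5),
\end{equation}
with $\rho(z)=0$ if there is no such $r$. One may think of $\rho$ as the local wavelength of $u$. By the monotonicity of $N^*$,
\begin{equation}\label{2.11}
|\rho(z)-\rho(z')|\le|z-z'|.
\end{equation}

\begin{lemma}\label{carleson}
There is a choice of the constant $\Lambda$ for which the following holds. Suppose that $B(0,8)\subset B_0$, and that $N^*(z,r_1)\le K$ for all $|z|\le4$. Then
\begin{equation}\label{2.12}
\int_{B(0,3)}\frac{dz}{\rho(z)}\le C\bigl(1+\mu(B(0,8))+K^{1/2}\bigr),
\end{equation}
where $C$ does not depend on $K$.
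\end{lemma}

\begin{proof}
We may assume that $\mu(B(0,8))<\infty$. For $k\ge W$ let
\begin{gather*}
h_k(z)=N^*(z,2^{-k}),\qquad E_k=\{z\in B(0,4):\ h_k(z)>\Lambda\},\\
b_k=2^k\int_{E_k}h_k(z)^{1/2}\,\omega(z)\,dz,\qquad\text{where }\omega(z)=4-|z|.
\end{gather*}
If $z\in B(0,3)$ and $\rho(z)<2^{-k}$, then $z\in E_k$. So the left side of \eqref{2.12} is at most $C(1+\sum_{k\ge W} b_k)$, and it suffices to bound this sum.

Since $h_k\le K$ on $B(0,4)$, we have
\begin{equation}\label{2.13}
b_k\le C2^kK^{1/2}.
\end{equation}
We shall also need the qualitative fact that
\begin{equation}\label{2.14}
\sup_kb_k<\infty.
\end{equation}
To see this, let $k\ge W+2$, $r=2^{-k}$ and $z\in E_k$. By \eqref{H2} there is a point of $Z$ in $B(z,2r)$, and so $\mu(B(z,3r))\ge c_0(K)r^{n-1}$ by \eqref{H3}. Integrating over $z\in E_k$ gives $|E_k|\le C_K2^{-k}\mu(B(0,8))$, and \eqref{2.14} follows.

Now let $k\ge2W$ and $r=2^{-k}$, and set $\Theta=(32a)^2$. We write
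$$b_k=I+II+III.$$
Here $I$ is the contribution of the points of $E_k$ where $\omega(z)\le12ar$, $II$ is that of the remaining points where $h_{k-W}(z)>\Theta h_k(z)$, and $III$ is that of the rest. The first two terms satisfy
\begin{equation}\label{2.15}
I\le C2^{-k}K^{1/2},\qquad II\le2^W\Theta^{-1/2}b_{k-W}=\tfrac14b_{k-W}.
\end{equation}

Let $z$ be a point contributing to $III$. If $\Lambda\ge2C_0$, then by \eqref{2.5} there is an $R=2^jr$, with $0\le j\le W-2$, so that
$$N(z,R)\ge h_k(z)/(2C_0W).$$
Since $4R\le8ar=2^{-(k-W)}$, we then have
$$m(z,4R)-m(z,R)\le2h_{k-W}(z)\le2\Theta h_k(z)\le4C_0W\Theta\,N(z,R).$$
So $u$ has $4C_0W\Theta$-stable growth on $B(z,R)$. We shall use Lemma~\ref{spread} with this stability constant and with an $\eta$ to be fixed below, and we take
$$\Lambda=\max\{N_0,\ 2C_0WN_2\}.$$
Then \eqref{2.7} holds on $B(z,R)$. If $y\in B(z,3R)$, then $|y-z|<6ar$, and hence $\omega(z)\le2\omega(y)$. Let $Y_k$ be the set of points of $B(0,4)$ within distance $6ar$ of $E_k$. Multiplying \eqref{2.7} by $2^k\omega(z)$ and integrating in $z$, we get
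\begin{equation}\label{2.16}
III\le C_1\sum_{j=0}^{W-2}\sum_{l=2}^L\gamma_l\,2^{k+l}\int_{Y_k}\nu(y,2^{j-k-l})^{1/2}\,\omega(y)\,dy,
\end{equation}
where $C_1$ depends only on $n$, $a$ and $C_0$.

Fix $j$ and $l$, and put $\delta=2^{j-k-l}$ and $k'=k+l-j-3$. Then
$$8\delta=2^{-k'},\quad \delta\le ar/2,\quad k-W\le k'\le k+L,\quad 2^{k+l}\le16a\,2^{k'}.$$
Since $\nu(y,\delta)\le h_{k'}(y)$, we have
\begin{equation}\label{2.17}
2^{k+l}\int_{E_{k'}}\nu(y,\delta)^{1/2}\,\omega(y)\,dy\le16a\,b_{k'}.
\end{equation}

Next, suppose that $y\in Y_k\setminus E_{k'}$ and $\nu(y,\delta)>0$. Then $N^*(y,8\delta)\le\Lambda$, and in particular $\nu(y,\delta)\le\Lambda$. By \eqref{H2}, $Z$ meets $B(y,4\delta)$, and so \eqref{H3} gives
$$\mu(B(y,6\delta))\ge c_0(\Lambda)\,\delta^{n-1}.$$
Each $w\in B(y,6\delta)$ satisfies $N^*(w,2\delta)\le\Lambda$, which implies that $\rho(w)\ge2\delta$. Also, $w$ is within distance $9ar$ of $E_k$, on which $\rho\le r$. By \eqref{2.11}, we conclude that
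$$B(y,6\delta)\subset S_k=\{w\in B(0,5):\ 2^{-k-L}\le\rho(w)\le10a\,2^{-k}\}.$$
Since $2^{k+l}\delta\le2a$, Fubini's theorem now yields
\begin{multline}\label{2.18}
2^{k+l}\int_{Y_k\setminus E_{k'}}\nu(y,\delta)^{1/2}\,\omega(y)\,dy\\
\le C_\Lambda2^{k+l}\delta^{1-n}\int\mu\bigl(B(y,6\delta)\cap S_k\bigr)\,dy\le C'_\Lambda\,\mu(S_k).
\end{multline}

We now fix $\eta=(64aC_1W)^{-1}$. This determines $L$, $N_2$ and $\Lambda$. If we combine \eqref{2.15}--\eqref{2.18}, we find that there are $\beta_i\ge0$, independent of $k$ and with $\sum\beta_i\le1/2$, so that
$$b_k\le\sum_{i=-W}^L\beta_i\,b_{k+i}+C\bigl(\mu(S_k)+2^{-k}K^{1/2}\bigr),\quad k\ge2W.$$
The sets $S_k$ have bounded overlap. If we sum over $2W\le k\le T$ and use \eqref{2.13} for $k<2W$, we therefore obtain
$$\sum_{k=W}^Tb_k\le\sum_{k=T+1}^{T+L}b_k+C\bigl(\mu(B(0,8))+K^{1/2}\bigr).$$
By \eqref{2.14} the right side is bounded in $T$, so $\sum b_k$ converges. Consequently the first term on the right tends to zero as $T\to\infty$, which gives \eqref{2.12}.
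\end{proof}

\begin{proof}[Proof of Theorem~\ref{abs}]
Let $B_1=B(x,8r)$. We may assume that $\mu(B_1)<\infty$. Set
$$F=\inf\Bigl\{\frac{\mu(B(y,8t))}{t^{n-1}(1+N(y,t))}:\ B(y,8t)\subset B_1,\ \ Z\cap B(y,4t)\ne\emptyset\Bigr\}.$$
Our task is to show that $F\ge c$.

We first observe that $F>0$. Since $\overline{B_1}\subset B_0$, the function $N(y,t)$ is bounded on the set where $B(y,2t)\subset B_1$, by a constant that depends on $u$. For small $t$ this follows from \eqref{H1} with a fixed $R$, and for the other $t$ it follows from continuity. So \eqref{H3} gives $F>0$.

We may therefore choose $(y,t)$ for which the above ratio is at most $2F$. After rescaling, we may assume that $(y,t)=(0,1)$ and $m(0,1)=0$. With $N=N(0,1)$, we then have
\begin{equation}\label{2.19}
\mu(B(0,8))\le2F(1+N).
\end{equation}
Thus it is enough to prove that
\begin{equation}\label{2.20}
\mu(B(0,8))\ge c(1+N).
\end{equation}

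Let $|z|\le4$ and $\delta\le1/2$. By \eqref{H2} and the definition of $F$,
$$F\delta^{n-1}\nu(z,\delta)\le\mu(B(z,8\delta)).$$
Together with \eqref{2.19} and Fubini's theorem, this gives the two bounds
\begin{equation}\label{2.21}
\nu(z,\delta)\le2\delta^{1-n}(1+N),\qquad\int_{B(0,4)}\nu(z,\delta)\,dz\le C\delta(1+N).
\end{equation}
The first of these and \eqref{2.5} imply that
\begin{equation}\label{2.22}
N^*(z,r_1)\le C(1+N),\quad|z|\le4.
\end{equation}
Since $Z$ meets $B(0,4)$, \eqref{2.22} and \eqref{H3} give \eqref{2.20} whenever $N$ is less than any fixed constant. So from now on we may assume that $N$ is large.

If $1\le t\le15/4$, then $B(0,t+1/4)$ is covered by $O(1)$ balls $B(z,1)$ with $|z|\le t-1/2$. By \eqref{2.21}, for such $z$,
$$m(z,1)\le m(z,1/2)+CN\le m(0,t)+CN.$$
Hence $m(0,t+1/4)\le m(0,t)+CN$. Iterating this, we find that $u$ has $\Theta_0$-stable growth on $B(0,1)$ for a fixed constant $\Theta_0$. Let $x_0$ be given by Lemma~\ref{high}, for a small $s$ to be fixed below.

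Let $\rho$ be as in Lemma~\ref{carleson}, and set $\Phi(z)=m(z,\rho(z)/2)$ where $\rho(z)>0$. By \eqref{2.10} and continuity, $N(z,\rho(z)/2)\le\Lambda$. If $|z'-z|\le\rho(z)/4$, then $B(z',\rho(z')/2)\subset B(z,\rho(z))$ by \eqref{2.11}. Therefore,
\begin{equation}\label{2.23}
\Phi(z')\le\Phi(z)+\Lambda,\quad\text{if }|z'-z|\le\rho(z)/4.
\end{equation}
For $y\in B(x_0,s)$ let
$$T(y)=\int_0^1\frac{dt}{\rho(y-(1-t)x_0)}.$$
Suppose that $T(y)<\infty$. By \eqref{2.11}, $\rho$ is then positive on the segment from $y-x_0$ to $y$. We move along this segment, taking a step of length $\rho(z)/4$ from each point $z$ that we reach, the last step possibly being shorter. Since $|x_0|\le5/2$, each full step contributes at least $2/25$ to $T(y)$. Also, $\Phi(y-x_0)\le m(0,1)=0$. So \eqref{2.23} yields
\begin{equation}\label{2.24}
\Phi(y)\le\Lambda\bigl(1+13\,T(y)\bigr).
\end{equation}

Let $\delta$ be the largest dyadic number not exceeding $\min\{s^{n+1},\rho(y)/2\}$. Then $m(y,\delta)\le\Phi(y)$ and $\log_2(s^{n+1}/\delta)\le4/\rho(y)$. By \eqref{2.6} and \eqref{2.24},
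$$\tfrac34N\le m(y,s^{n+1})\le\sum_{2^{-l}<s^{n+1}}\nu(y,2^{-l})+C\Bigl(1+T(y)+\frac1{\rho(y)}\Bigr).$$
This is trivially valid when $T(y)=\infty$ as well.

We now average over $y\in B(x_0,s)$. By \eqref{2.21}, the average of the sum is at most $Cs^{-n}s^{n+1}N$, and we fix $s$ so small that this is at most $N/4$. The averages of $T$ and of $1/\rho$ are at most $Cs^{-n}\int_{B(0,3)}dz/\rho$. By Lemma~\ref{carleson} and \eqref{2.22}, we conclude that
$$\tfrac12N\le C\bigl(1+\mu(B(0,8))+N^{1/2}\bigr).$$
Since $N$ is large, this gives \eqref{2.20}.
\end{proof}

\section{Doubling and sign changes for critically singular potentials}\label{pdesec}

We shall now verify the hypotheses of Theorem~\ref{abs} and deduce Theorem~\ref{local}. Let $\Omega\subset\R^n$ be a ball, and let $P=\mathrm{div}(A\nabla)$, where $A$ is real, symmetric, uniformly elliptic and Lipschitz in a neighborhood of $\overline\Omega$. Constants may depend on $A$ and $\Omega$, but not on $V$ or $u$. We shall write
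$$p=\tfrac{2n}{n-2},\qquad p'=\tfrac{2n}{n+2},\qquad\av f_{x,r}=\Bigl(\frac1{|B(x,r)|}\int_{B(x,r)}f^2\Bigr)^{1/2}.$$

The Carleman estimate that we need is Theorem I in \cite[\S2.1]{MV}, in the case where there are no lower order terms. It is a version of \cite[Corollary 3.3]{KT}. For the Euclidean Laplacian it goes back to \cite{JK}.

\begin{proposition}\label{carl}
There are positive constants $r_0,\tau_0,H,C$ with the following property. Let $x_0\in\Omega$ and $\tau>\tau_0$. Let $v\in H^1$ have compact support in $B(x_0,r_0)\setminus\{x_0\}$, with $Pv\in L^{p'}$. Then there is a function $\phi$, which may depend on $\tau$ and $v$, so that
\begin{equation}\label{3.1}
\|e^\phi v\|_p\le C\|e^\phi Pv\|_{p'},
\end{equation}
and, in polar coordinates about $x_0$,
\begin{equation}\label{3.2}
\tau\le-r\partial_r\phi\le H\tau,\qquad|\nabla_\theta\phi|\le H\tau.
\end{equation}
\end{proposition}

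For the rest of this section we assume that $B_0\subset\Omega$ is a ball of radius at most $r_0$, that $u\not\equiv0$, and that
\begin{equation}\label{3.3}
Pu=Vu\ \text{ in }B_0,\qquad\|V\|_{L^{n/2}(B_0)}\le\e_0,
\end{equation}
where $V$ is real and $\e_0$ is small. We shall use two elementary facts from the appendix: the energy estimate \eqref{5.2} and Lemma~\ref{harnack}.

\begin{lemma}\label{doubling}
The function $u$ does not vanish almost everywhere on any ball, and it satisfies \eqref{H1}.
\end{lemma}

\begin{proof}
Let $a\ge4$ be a power of two with $\log(a/2)\ge\pi H+1$. Place the center $x$ at the origin, and write $\|u\|_{(t)}$ for the $L^2$ norm of $u$ on $B(0,t)$. We claim that if $r\le R$, $B(0,aR)\subset B_0$ and $\|u\|_{(R)}>0$, then
\begin{equation}\label{3.4}
\|u\|_{(2r)}\le CQ^C\|u\|_{(r)},\quad\text{where }Q=\|u\|_{(aR)}/\|u\|_{(R)}.
\end{equation}
This is obvious if $\|u\|_{(r)}\ge\frac12\|u\|_{(R)}$, so we assume that this is not the case.

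Let $\zeta$ be a smooth radial cutoff which equals one for $3r/4\le|y|\le aR/2$ and is supported where $r/2\le|y|\le3aR/4$, with the natural derivative bounds. Apply Proposition~\ref{carl} to $v=\zeta u$. We have
$$Pv=Vv+2A\nabla\zeta\cdot\nabla u+uP\zeta.$$
Since $\|e^\phi Vv\|_{p'}\le\e_0\|e^\phi v\|_p$, the potential can be absorbed into the left side of \eqref{3.1}. The other two terms are estimated by H\"older's inequality and \eqref{5.2}. Let $\phi_1$ and $\phi_2$ be the suprema of $\phi$ over $r/2\le|y|\le r$ and over $aR/2\le|y|\le aR$, respectively. We obtain
$$\|e^\phi v\|_p\le C\bigl(r^{-1}e^{\phi_1}\|u\|_{(r)}+R^{-1}e^{\phi_2}\|u\|_{(aR)}\bigr).$$

By \eqref{3.2} and the choice of $a$, we have $\phi\ge\phi_2+\tau$ for $r\le|y|\le R$, and $\phi\ge\phi_1-C\tau$ for $r\le|y|\le2r$. Also, $\|u\|_{L^2(r<|y|<R)}\ge\frac12\|u\|_{(R)}$. So, by H\"older's inequality,
\begin{multline*}
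R^{-1}e^{\phi_2+\tau}\|u\|_{(R)}+r^{-1}e^{\phi_1-C\tau}\|u\|_{L^2(r<|y|<2r)}\\
\le C\bigl(r^{-1}e^{\phi_1}\|u\|_{(r)}+R^{-1}e^{\phi_2}\|u\|_{(aR)}\bigr).
\end{multline*}
We use this with $\tau=C'+\log Q$, where $C'$ is a large constant. The last term is then absorbed by the first one, and what remains yields \eqref{3.4}.

Iterating \eqref{3.4} shows that if $u$ vanishes near $x$ and $B(x,aR)\subset B_0$, then $u$ vanishes on $B(x,R)$. Thus the set of points near which $u$ vanishes is both open and closed in $B_0$, and so it is empty. Taking logarithms in \eqref{3.4} now gives \eqref{H1}.
\end{proof}

Let $Z=Z(u)$. If $x\notin Z$, then by Lemmas~\ref{doubling} and \ref{harnack}, either $u>0$ almost everywhere near $x$ or $u<0$ almost everywhere near $x$. By connectedness,
\begin{equation}\label{3.5}
u>0\ \text{a.e.}\quad\text{or}\quad u<0\ \text{a.e.}\quad\text{on each connected open set disjoint from }Z.
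\end{equation}
In particular, suppose that $B(x,4r)\subset B_0$ is disjoint from $Z$. Lemma~\ref{harnack} on $B(x,2r)$, with a small fixed $t$, shows that $|u|\ge t\av u_{x,2r}$ on at least half of $B(x,r)$. Hence $N(x,r)$ is bounded by a constant. This proves \eqref{H2}.

We take $\mu$ to be the restriction of $\Hn$ to the measure-theoretic boundary of $\{u>0\}$. By \eqref{3.5} this boundary is contained in $Z$. Federer's criterion and the relative isoperimetric inequality (see \cite[Chapter 5]{EG}) give, for balls $B\subset B_0$,
$$\mu(B)\ge c\min\bigl\{|\{u>0\}\cap B|,\ |\{u<0\}\cap B|\bigr\}^{(n-1)/n}.$$
So \eqref{H3} is a consequence of the next lemma, applied to $u$ and to $-u$.

\begin{lemma}\label{sign}
If $z\in Z$, $B(z,r)\subset B_0$ and $N^*(z,r)\le K$, then
$$|\{u<0\}\cap B(z,r)|\ge c_K\,r^n.$$
\end{lemma}

\begin{proof}
For $B(y,t)\subset B(z,r)$, let $\alpha(y,t)=\av{u_-}_{y,t}/\av u_{y,t}$, where $u_\pm=\max\{\pm u,0\}$. We claim that there is an $\alpha_K>0$ so that $\alpha(y,t)\le\alpha_K$ implies
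\begin{equation}\label{3.6}
\alpha(y,t/4)\le\alpha_K\quad\text{and}\quad|\{u<0\}\cap B(y,t/4)|\le\tfrac12|B(y,t/4)|.
\end{equation}

Write $\alpha=\alpha(y,t)$, which we may assume is positive. Since $N^*(z,r)\le K$, we have $\av u_{y,t}\le C_K\av u_{y,t/4}$. By \eqref{5.1} there is a solution $v$ of $Pv=Vv$ in $B(y,t/2)$ with $v-u_-\in H^1_0(B(y,t/2))$. Testing the equation with $v-u_-$, and then using \eqref{5.2} and Poincar\'e's inequality, we get
$$\av v_{y,t/2}\le C\av{u_-}_{y,t}\le C_K\,\alpha\,\av u_{y,t/4}.$$
The solution $w=u+v$ has boundary values $u_+\geq0$. Testing with $w_-$ and using \eqref{5.1} shows that $w\ge0$. If $\alpha_K$ is small, then $\av w_{y,t/4}\ge\frac12\av u_{y,t/4}$, and hence
$$\av v_{y,t/4}\le C_K\,\alpha\,\av w_{y,t/4}.$$

At a point where $u<0$ we have $w<v$. So at such a point either $w\le\alpha^{1/2}\av w_{y,t/4}$ or $v>\alpha^{1/2}\av w_{y,t/4}$. Lemma~\ref{harnack} and Chebyshev's inequality therefore give
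$$|\{u<0\}\cap B(y,t/4)|\le C_K\,\alpha^{q/2}\,t^n,$$
with $q\in(0,1)$ as in that lemma. By H\"older's inequality and \eqref{5.2}, this implies
$$\av{u_-}_{y,t/4}\le C_K\,\alpha^{q/2n}\av{u_-}_{y,t},\quad\text{and so}\quad\alpha(y,t/4)\le C_K\,\alpha^{1+q/2n}.$$
This proves \eqref{3.6} if $\alpha_K$ is small enough.

Now let $\theta=r^{-n}|\{u<0\}\cap B(z,r)|$. If $y\in B(z,r/4)$, then
$$B(z,r/4)\subset B(y,r/2)\subset B(z,3r/4).$$
So H\"older's inequality and \eqref{5.2} give $\alpha(y,r/2)\le Ce^{2K}\theta^{1/n}$. If this were at most $\alpha_K$, we could iterate \eqref{3.6} and conclude that no $y\in B(z,r/4)$ is a density point of $\{u<0\}$. Then $u\ge0$ almost everywhere near $z$, contradicting $z\in Z$. Hence $\theta\ge c_K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
If $r_0$ is small, then $B$ lies in one of finitely many fixed coordinate balls $\Omega$. There the equation reads $Pu=(\det g)^{1/2}Vu$, with $A=(\det g)^{1/2}g^{-1}$. Euclidean and Riemannian distances and measures are comparable. So there is a fixed $\sigma>0$ such that $B(x,\sigma r)\subset B_g(x,r/4)$, and such that $B(y,9\sigma r)\subset B$ for all $y\in B_g(x,r/2)$.

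If $\e_0$ is small, then \eqref{3.3} holds on each ball $B_0=B(y,9\sigma r)$. Moreover, $u\not\equiv0$ there, by Lemma~\ref{doubling} and the connectedness of $B$. So Theorem~\ref{abs} applies. Let $X=r^{1-n}\mu(B)$. Taking $y\in Z(u)$ in \eqref{2.4} gives $X\ge c$. By \eqref{2.4} and \eqref{H2}, we then have
$$N(y,\sigma r)\le N_0+CX\le C'X,\quad\text{for all }y\in B_g(x,r/2).$$

Any $y\in B_g(x,r/2)$ can be joined to $x$ by a chain of $O(1)$ points $y_j\in B_g(x,r/2)$ with $|y_{j+1}-y_j|\le\sigma r$. Since
$$m(y_{j+1},\sigma r)\le m(y_j,\sigma r)+N(y_j,\sigma r),$$
we get $m(y,\sigma r)\le m(x,\sigma r)+CX$. Finally, $O(1)$ of the balls $B(y,\sigma r)$ cover $B_g(x,r/2)$. So the logarithm in \eqref{1.6} is at most $CX$, which completes the proof.
\end{proof}

\section{Lower bounds for eigenfunctions on compact manifolds}

To prove Theorem~\ref{yau} we shall use Theorem~\ref{local} at the wavelength scale. Let $u$ be as in Theorem~\ref{yau}.

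\begin{proposition}\label{wave}
There are $R\geq1$ and $\e_1,c,C>0$, depending only on $(M,g)$, so that if $\la\ge C$ and
\begin{equation}\label{4.1}
\|V\|_{L^{n/2}(B_g(x,2R/\la))}\le\e_1,
\end{equation}
then $\Hn\bigl(Z(u)\cap B_g(x,2R/\la)\bigr)\ge c\la^{1-n}$.
\end{proposition}

\begin{proof}
On all sufficiently small balls, $V-\la^2$ has small $L^{n/2}$ norm. So Lemma~\ref{doubling} and \eqref{3.5} apply to $u$ throughout $M$.

We first show that $Z(u)$ meets $B_g(x,R/\la)$. If it does not, we may assume that $u>0$ almost everywhere on this ball. Let $\zeta=\max\{R/\la-d_g(x,\cdot),0\}$. Test the equation with $\zeta^2/(u+\delta)$, complete the square, and let $\delta\searrow0$. This gives
$$\la^2\int\zeta^2\le\int|\nabla_g\zeta|^2+\int|V|\zeta^2.$$
If $\e_1$ is small and $R/\la$ is small, then by \eqref{4.1} and Sobolev's inequality the right side is at most
$$2\int|\nabla_g\zeta|^2\le C(\la/R)^2\int\zeta^2.$$
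This is a contradiction if $R$ is fixed to be large enough.

So there is a point $z\in Z(u)\cap B_g(x,R/\la)$. For $0<\sigma\le1$,
$$\|V-\la^2\|_{L^{n/2}(B_g(z,\sigma/\la))}\le\e_1+C\sigma^2,$$
which is at most $\e_0$ if $\e_1$ and $\sigma$ are small. We obtain the result by applying Theorem~\ref{local} on $B_g(z,\sigma/\la)$ with the potential $V-\la^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{yau}]
For large $\la$ we can find at least $c_1\la^n$ disjoint balls of radius $2R/\la$ in $M$. The number of them for which \eqref{4.1} fails is at most $(\|V\|_{L^{n/2}}/\e_1)^{n/2}$. This is less than $c_1\la^n/2$ for $\la$ as in \eqref{1.4}. Summing the bounds in Proposition~\ref{wave} over the remaining balls gives \eqref{1.4}.

To prove \eqref{1.5}, we split the potential into a bounded part and a part with small critical norm, as in \cite{BHSS}. Fix $K$ so large that $V\mathbf 1_{\{|V|>K\}}$ has norm at most $\e_1/2$ in $L^{n/2}(M)$. Then, for every $x\in M$,
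$$\|V\|_{L^{n/2}(B_g(x,2R/\la))}\le\e_1/2+CK(R/\la)^2.$$
So there is a $\la_V$ such that \eqref{4.1} holds for all $x$ when $\la\ge\la_V$. A ball $B$ of radius at least $4R/\la$ contains at least $c\la^n\mathrm{Vol}_g(B)$ disjoint balls of radius $2R/\la$. Therefore \eqref{1.5} also follows from Proposition~\ref{wave}.
\end{proof}

\section{Appendix: Energy estimates and a substitute for Harnack's inequality}

Here we supply the two facts used in \S\ref{pdesec}. Only the ellipticity of $A$ is needed. Let $B$ be a ball with $\|V\|_{L^{n/2}(B)}\le\e_0$. If $\e_0$ is small, the inequalities of H\"older and Sobolev give
\begin{equation}\label{5.1}
\int|V|f^2\le\frac12\int A\nabla f\cdot\nabla f,\quad f\in H_0^1(B).
\end{equation}
Let $Pu=Vu$ in $B$, let $f$ be one of $u$, $u_+$, $u_-$, and let $\zeta\in C_0^\infty(B)$. Testing the equation with $\zeta^2f$ yields
$$\int A\nabla(\zeta f)\cdot\nabla(\zeta f)+\int V(\zeta f)^2=\int f^2A\nabla\zeta\cdot\nabla\zeta.$$
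By \eqref{5.1} and Sobolev's inequality, if $t<t'$ and $B(x,t')\subset B$, we therefore have
\begin{equation}\label{5.2}
\|\nabla f\|_{L^2(B(x,t))}+\|f\|_{L^p(B(x,t))}\le C(t'-t)^{-1}\|f\|_{L^2(B(x,t'))}.
\end{equation}

The following lemma is the part of Moser's argument \cite{Mo} that survives for $L^{n/2}$ potentials.

\begin{lemma}\label{harnack}
There are $q\in(0,1)$ and $C$ so that if $w\ge0$ solves $Pw=Vw$ in $B(x,2r)\subset B$ and $\av w_{x,r}>0$, then
\begin{equation}\label{5.3}
\bigl|\{y\in B(x,r):\ w(y)\le t\av w_{x,r}\}\bigr|\le Ct^q\,r^n,\quad t>0.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $x=0$ and $r=1$. Let $f=\log(w+\delta)$, where $\delta>0$. Testing with $\zeta^2/(w+\delta)$ and using \eqref{5.1} gives
$$\int\zeta^2|\nabla f|^2\le C\int|\nabla\zeta|^2,\quad\zeta\in C_0^\infty(B(0,2)).$$
Let $D=B(0,3/2)$. It follows that $\int_{D\cap B'}|\nabla f|\le Ct^{n-1}$ for all balls $B'$ of radius $t$. By the John--Nirenberg inequality \cite[Theorem 7.21]{GT}, there is a $q\in(0,1)$ so that $\int_De^{qf}\int_De^{-qf}\le C$. Letting $\delta\searrow0$, we get
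\begin{equation}\label{5.4}
\int_Dw^q\int_Dw^{-q}\le C.
\end{equation}

Next, interpolate $L^2$ between $L^q$ and $L^p$, and use \eqref{5.2} and Young's inequality. For $1\le t<t'\le3/2$ this gives
$$\|w\|_{L^2(B(0,t))}\le\tfrac12\|w\|_{L^2(B(0,t'))}+C(t'-t)^{-C}\|w\|_{L^q(D)}.$$
Iterating along the radii $\frac32-\frac12\theta^j$, $j\ge0$, with $\theta<1$ close to one, we obtain $\av w_{0,1}\le C\|w\|_{L^q(D)}$. Combined with \eqref{5.4}, this shows that $\int_Dw^{-q}\le C\av w_{0,1}^{-q}$, and \eqref{5.3} follows from Chebyshev's inequality.
\end{proof}

\end{document}
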